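\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\MM{{\mathcal M}}
\newcommand\WW{{\mathcal W}}

\begin{document}

\begin{center}
{\LARGE \bf A Calder\'on--Zygmund inequality}
\vskip 2mm
{\LARGE \bf for the optimal matching problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 6mm

\begin{abstract}
Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be independent and uniform on $[0,1]^d$, $d\geq 3$, and let the permutation $\sigma$ minimize $\sum_i|X_i-Y_{\sigma(i)}|^p$ for some $p>1$. We prove that for every finite $q\geq 1$,
$$
\E\Big[\frac1n\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^q\Big]\approx n^{-q/d}.
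$$
This behaviour was conjectured by M.~D'Achille, F.~Mattesini and D.~Trevisan, and was known on the torus up to logarithmic factors. We derive it from a deterministic inequality. Let $m$ have a continuous positive density on a convex body or on a closed Riemannian manifold, with distance $\rho$. If $\pi$ is optimal for the cost $\rho^p$ between arbitrary probability measures $\mu$ and $\nu$, then
$$
\Big(\int\rho^q\,d\pi\Big)^{1/q}\leq C\big(W_q(\mu,m)+W_q(\nu,m)\big),\qquad 1<p\leq q<\infty .
$$
We also obtain the sharp order in dimension two, and a Lipschitz stability estimate in $L^q$ for smooth Brenier maps. The proofs localize the PDE and Hopf--Lax duality method of L.~Ambrosio, F.~Stra and D.~Trevisan.
\end{abstract}

\section{Introduction and main results}\label{S1}

The optimal matching problem asks how efficiently two random samples can be paired. Most of the literature concerns the minimal cost. This paper concerns the lengths of the edges of the matching which achieves it.

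Let $(M,\rho)$ be a compact metric space and $p\geq1$. The Kantorovich distance between probability measures $\mu$ and $\nu$ on $M$ is
$$
W_p(\mu,\nu)=\min_\pi\Big(\int_{M\times M}\rho^p\,d\pi\Big)^{1/p},
$$
where $\pi$ runs over the couplings of $\mu$ and $\nu$ (see \cite{V09}). A minimizer is called \emph{$p$-optimal}. Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$, $n\geq2$, be independent with common law $m$, and set $\mu^n=\frac1n\sum_i\delta_{X_i}$, $\nu^n=\frac1n\sum_i\delta_{Y_i}$. By Birkhoff's theorem, a permutation $\sigma$ minimizing $\sum_i\rho(X_i,Y_{\sigma(i)})^p$ induces a $p$-optimal coupling of $\mu^n$ and $\nu^n$. We call it a $p$-optimal matching.

For the uniform law on $[0,1]^d$, the Ajtai--Koml\'os--Tusn\'ady theorem and its extensions (see \cite{AKT84,T14,L17}) give, for every finite $q\geq1$,
\begin{equation}\label{AKT}
\E\big[W_q^q(\mu^n,\nu^n)\big]\approx r_n^q,\qquad\text{where}\quad
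r_n=\begin{cases}\sqrt{(\log n)/n}, & d=2,\\ n^{-1/d}, & d\geq3.\end{cases}
\end{equation}
Here and below, $A\lesssim B$ stands for $A\leq CB$, with $C$ depending only on the space, the reference measure $m$, the cost and the exponents. The two-sided bound is written $A\approx B$.

The matching behind \eqref{AKT} depends on $q$. If $p<q$, the $p$-optimal matching could contain a few long edges, negligible in its $p$-cost but dominant in its $q$-cost. A conjecture of M.~D'Achille, F.~Mattesini and D.~Trevisan (see \cite{GKT26}) predicts that this does not happen when $d\geq3$: every moment of the edge length should be of the order of the interparticle distance $n^{-1/d}$. The closest result is due to M.~Goldman, L.~Koch and D.~Trevisan \cite{GKT26}, who prove this on the torus up to logarithmic factors. They combine a large-scale regularity theory for the cost $\rho^p$ with tail bounds on local matching costs. For $p=2$, precise estimates on the optimal map from the uniform measure to $\mu^n$ were obtained earlier on the torus \cite{GHO21,GH22,GHO25} and, in the $L^2$ sense, on surfaces \cite{AGT19}.

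All these works rest on the ansatz of \cite{CLPS14}, according to which transport between measures close to $m$ is governed by an elliptic equation. L.~Ambrosio, F.~Stra and D.~Trevisan \cite{AST19} made it rigorous and found the exact asymptotics of the quadratic cost in dimension two. J.-X.~Zhu \cite{Z19} streamlined the argument and carried it over to the Jacobi model. For $p\neq2$ the relevant operator is the $p'$-Laplacian, $p'=p/(p-1)$; see \cite{ATV24,AGGT26}.

\bigskip

We use this method to prove the conjecture for every $p>1$, with no logarithmic loss. Throughout, $d\geq2$ and $(M,\rho)$ is either
\begin{itemize}
\item a convex body of $\R^d$ (compact, with non-empty interior) with the Euclidean distance, or
\item a compact connected smooth Riemannian manifold of dimension $d$ without boundary, with the geodesic distance.
\end{itemize}
The probability measure $m$ has a continuous, strictly positive density on $M$.

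\begin{theorem}\label{t1}
Let $1<p<\infty$ and let $\sigma$ be a $p$-optimal matching. For every $1\leq q<\infty$,
$$
\E\Big[\frac1n\sum_{i=1}^n\rho(X_i,Y_{\sigma(i)})^q\Big]\lesssim r_n^q .
$$
\end{theorem}

By \eqref{AKT}, no matching of uniform samples on the cube has a $q$-cost of smaller order. Theorem~\ref{t1} follows from an inequality which involves no randomness.

\begin{theorem}\label{t2}
Let $1<p\leq q<\infty$. There is $C=C(M,m,p,q)$ such that, for all probability measures $\mu,\nu$ on $M$ and every $p$-optimal coupling $\pi$ of $\mu$ and $\nu$,
$$
\Big(\int_{M\times M}\rho^q\,d\pi\Big)^{1/q}\leq C\big(W_q(\mu,m)+W_q(\nu,m)\big).
$$
\end{theorem}

Taking $\mu=m$, the $p$-optimal map from $m$ to an arbitrary measure is thus $q$-optimal up to a constant, for every finite $q\geq p$. Since no independence is required, Theorem~\ref{t2} applies as well to dependent samples and to deterministic point sets. It is false for $p=1$ and for $q=\infty$ (Remark~\ref{r1}). We make no claim about random matchings with $p=1$.

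The proof also covers measures close to two different laws.

\begin{theorem}\label{t3}
Let $M$ be a convex body and let $\Phi\in C^2(M)$ have a positive definite Hessian at every point of $M$. Let $T=\nabla\Phi$, $m'=T_\#m$ and $2\leq q<\infty$. For all probability measures $\mu$ on $M$ and $\nu$ on $T(M)$, every $2$-optimal coupling $\pi$ of $\mu$ and $\nu$ in $\R^d$ satisfies
$$
\Big(\int|y-T(x)|^q\,d\pi(x,y)\Big)^{1/q}\leq C(M,m,\Phi,q)\big(W_q(\mu,m)+W_q(\nu,m')\big).
$$
\end{theorem}

The hypothesis holds for the Brenier map between positive H\"older densities on smooth uniformly convex domains \cite{C96}. The case $q=2$ is known \cite{G11,MBNW24}. For samples from $m$ and $m'$, it follows that the quadratic optimal matching approximates $T$ at the rate $r_n$ in every $L^q$, $q<\infty$.

Theorem~\ref{t2} is a transport analogue of the nonlinear Calder\'on--Zygmund inequality of \cite{I83,DM93}. The idea of the proof comes from the lower bounds in \cite{AST19,Z19}. There, the Hopf--Lax formula turns a solution of the Poisson equation into a nearly optimal pair of Kantorovich potentials, whose difference is measured by the Dirichlet energy. We run this step backwards, and locally. Starting from the true potentials, the Hopf--Lax formula produces a function whose energy density is bounded pointwise by their difference. This function is nearly $p'$-harmonic on suitable balls, and its gradient determines the displacement.

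Harmonic approximation of optimal couplings originates in \cite{GO20,GHO21} and was extended to $p\neq2$ in \cite{K24,GKT26}. We give a short proof by duality of the version we need, which holds up to a convex boundary. We then apply the level set argument of L.~Caffarelli and I.~Peral \cite{CP98}. It is restricted to large balls, in the spirit of \cite{AD16}, with a minimal radius proportional to the level. No errors are summed over scales, so no logarithm appears.

Section~\ref{S2} lists the properties of the space and of the cost that are used. Sections~\ref{S3} to~\ref{S5} contain the tools: bounds on the displacement, energy estimates and level set estimates. Theorems~\ref{t2} and~\ref{t3} are proved in Section~\ref{S6}, and Theorem~\ref{t1} in Section~\ref{S7}.

\section{Costs, maximal function and $p'$-harmonic functions}\label{S2}

To prove Theorems~\ref{t2} and~\ref{t3} together, we let the cost $c$ be either $\rho^p/p$ or, in the setting of Theorem~\ref{t3} and with $p=2$,
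\begin{equation}\label{breg}
c(x,y)=\Phi(x)-\Phi(y)-\nabla\Phi(y)\cdot(x-y),\qquad x,y\in M .
\end{equation}
We write $B(o,R)$ for the open balls of $M$. If $B=B(o,R)$, then $tB=B(o,tR)$ and $\langle F\rangle_B=m(B)^{-1}\int_BF\,dm$. The norm of $L^s(m)$ is $\|\cdot\|_s$. The open ball of $\R^d$ with centre $0$ and radius $R$ is $B_R$, and $|K|$ is the Lebesgue measure of $K$.

There is a constant $\Lambda\geq1$ for which the following properties hold.

\medskip

(VG) Volume growth: $\Lambda^{-1}R^d\leq m(B(o,R))\leq\Lambda R^d$ for $0<R\leq\operatorname{diam}M$.

(CB) Cost bounds: $\Lambda^{-1}\rho^p\leq c\leq\Lambda\rho^p$ and, with $t=\rho(x,x')+\rho(y,y')$,
$$|c(x,y)-c(x',y')|\leq\Lambda t\,(\rho(x,y)+t)^{p-1}.$$

(MP) Midpoint property: $c(x,y)-c(x,o)-c(o,y)\geq\Lambda^{-1}\rho(x,y)^p$ whenever $o$ is the midpoint of a minimizing geodesic from $x$ to $y$.

(LF) Local flatness: for every $\varepsilon\in(0,\frac12)$ there is $R_\varepsilon\in(0,\operatorname{diam}M]$ such that every closed ball $\bar B(o,R_\varepsilon)$ admits a $\Lambda$-bi-Lipschitz map $\Psi$ onto a convex subset of $\R^d$, with $\Psi(o)=0$ and
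$$
(1-\varepsilon)\frac{|\Psi(x)-\Psi(y)|^p}{p}\leq c(x,y)\leq\frac{|\Psi(x)-\Psi(y)|^p}{p}.
$$
Moreover, on this convex set the image of $m$ has a density between $(1-\varepsilon)b$ and $(1+\varepsilon)b$, for some number $b\in[\Lambda^{-1},\Lambda]$.

\medskip

Property (VG) is standard. For $c=\rho^p/p$, (CB) is the mean value theorem and (MP) holds because $2^{1-p}<1$. For \eqref{breg}, (CB) follows from Taylor's formula and from $|\nabla_xc|+|\nabla_yc|\lesssim|x-y|$, and the left-hand side of (MP) equals $(\nabla\Phi(y)-\nabla\Phi(o))\cdot(y-o)$. For (LF), put $\theta=(1-\varepsilon/2)^{-1/p}$. Take $\Psi(x)=\theta(x-o)$ for the power cost on a convex body, $\Psi=\theta\exp_o^{-1}$ on a manifold, and $\Psi(x)=\theta\,\nabla^2\Phi(o)^{1/2}(x-o)$ for \eqref{breg}. The claims then follow from the uniform continuity of the metric, of $\nabla^2\Phi$ and of the density of $m$. Note that $\Lambda$ does not depend on $\varepsilon$.

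By (VG), balls of comparable radii have comparable measures. Hence the maximal function
$$\MM F(z)=\sup_{B\ni z}\,\langle|F|\rangle_B$$
is of weak type $(1,1)$ and is bounded on $L^s(m)$ for $s>1$ (see \cite{H01}). For $F\geq0$ and $B=B(o,t)$, we also have
\begin{equation}\label{loc}
\MM F\leq\MM(F1_{3B})+C\sup_{R\geq t}\,\langle F\rangle_{B(o,R)}\qquad\text{on }B .
\end{equation}
Indeed, a ball of radius $R$ meeting $B$ lies in $3B$ if $R\leq t$, and in $B(o,3R)$ otherwise.

The only input from regularity theory is the gradient bound for $p'$-harmonic functions with Neumann condition on a convex boundary.

\begin{theorem}[\cite{D83,BL14}]\label{t4}
Let $K\subset\bar B_6$ be a convex body with $|K|\geq v>0$. If $h\in W^{1,p'}(\R^d)$ satisfies
$$
\int_K|\nabla h|^{p'-2}\nabla h\cdot\nabla\zeta\,dx=0\qquad\text{for all }\zeta\in C_c^\infty(B_5),
$$
then $|\nabla h|^{p'}\leq C_0\int_K|\nabla h|^{p'}dx$ almost everywhere on $K\cap B_1$, where $C_0=C_0(d,p,v)$.
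\end{theorem}

At distance at least $\frac12$ from $\partial K$, this is the classical interior estimate \cite{D83}. Near a point $\hat x\in\partial K$, A.~Banerjee and J.~Lewis \cite{BL14} bound $|\nabla h|^{p'}$ on $K\cap(\hat x+B_R)$ by $CR^{-d}\int_{K\cap(\hat x+B_{4R})}|\nabla h|^{p'}dx$, where $C$ is controlled by $d$, $p$ and $R^d/|K\cap(\hat x+B_R)|$. We use $R=\frac12$, for which $|K\cap(\hat x+B_R)|\geq24^{-d}v$ by convexity.

\section{Displacement bounds}\label{S3}

In this section the lengths of the edges are dominated by a Lipschitz function, and the measures $\mu$ and $\nu$, which may be singular, are replaced by $m$.

A set $\Gamma\subset M\times M$ is \emph{$c$-monotone} if $c(x,y)+c(x',y')\leq c(x,y')+c(x',y)$ for all $(x,y),(x',y')\in\Gamma$. The support of an optimal coupling has this property \cite[Theorem~5.10]{V09}. For $\Gamma$ non-empty, define
$$
g_\Gamma(z)=\sup_{(x,y)\in\Gamma}\Big(\rho(x,y)-\frac12\rho(x,z)\Big)_+ .
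$$
This function is $\frac12$-Lipschitz and bounded by $\operatorname{diam}M$, and
\begin{equation}\label{ends}
\rho(x,y)\leq g_\Gamma(x),\qquad\rho(x,y)\leq2g_\Gamma(y)\qquad\text{for }(x,y)\in\Gamma .
\end{equation}
The next lemma is a form of the known fact that a long edge forces long edges nearby (see \cite{BJR07,GO20}).

\begin{lemma}\label{l5}
Let $\Gamma$ be $c$-monotone and let $F\geq0$ be measurable. Assume that for $m$-almost every $z'$ there is $(x',y')\in\Gamma$ with $\max\{\rho(z',x'),\rho(z',y')\}\leq F(z')$. Then $g_\Gamma\lesssim\MM F$.
\end{lemma}

\begin{proof}
Fix $z$, and $(x,y)\in\Gamma$ with $\ell=\rho(x,y)>\frac12\rho(x,z)$. Let $o$ be a midpoint of $x$ and $y$. By (MP) and (CB), there is $\kappa=\kappa(\Lambda,p)\in(0,1)$ such that $c(x,y')+c(x',y)<c(x,y)$ for all $x',y'\in B(o,\kappa\ell)$. No such pair $(x',y')$ can belong to $\Gamma$. Therefore $F\geq\kappa\ell/2$ almost everywhere on $B(o,\kappa\ell/2)$. As $z\in B(o,3\ell)$, (VG) gives $\MM F(z)\gtrsim\ell$.
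\end{proof}

From now until the end of Section~\ref{S5}, fix $q>p$, probability measures $\mu,\nu$ on $M$, and a coupling $\pi$ of $\mu$ and $\nu$ minimizing $\int c\,d\pi$. Set
$$\WW=W_q(\mu,m)+W_q(\nu,m).$$
By Kantorovich duality \cite[Theorem~5.10]{V09}, there are continuous functions $\varphi,\psi$ with
\begin{equation}\label{conj}
\psi(y)=\min_{x\in M}\,[\varphi(x)+c(x,y)],\qquad\varphi(x)=\max_{y\in M}\,[\psi(y)-c(x,y)],
\end{equation}
such that $\pi$ is concentrated on the closed $c$-monotone set
$$\Gamma=\{(x,y):\psi(y)-\varphi(x)=c(x,y)\}.$$

Let $\pi_1$ and $\pi_2$ be $q$-optimal couplings of $(m,\mu)$ and $(m,\nu)$, with supports $\Gamma_1$ and $\Gamma_2$. The gluing lemma provides a probability measure $\Pi$ on quadruples $(z,x,y,w)$ under which $(z,x)$, $(x,y)$ and $(w,y)$ have laws $\pi_1$, $\pi$ and $\pi_2$. The law $\gamma$ of $(z,w)$ is then a coupling of $m$ with itself. Let $k(z)$ be the conditional expectation of $\rho(z,w)$ given $z$, and put
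$$
f=\max\{g_{\Gamma_1},g_{\Gamma_2}\},\qquad g=\max\{f,g_\Gamma\}.
$$
Both functions are $\frac12$-Lipschitz. The function $f$ measures the data, and $g$ is the unknown. Our aim is to show that $\|g\|_q\lesssim\WW$.

\begin{proposition}\label{p6}
The following estimates hold.
\begin{enumerate}
\item[(i)] For $\Pi$-almost every $(z,x,y,w)$, we have $\rho(x,y)\leq2g(z)$ and $\rho(z,w)\leq24\min\{g(z),g(w)\}$.
\item[(ii)] $k+f\lesssim g\lesssim\MM(k+f)$ almost everywhere, and $\|f\|_q+\|g\|_p\lesssim\WW$.
\item[(iii)] $0\leq\varphi-\psi\lesssim g^p$ on $M$.
\item[(iv)] For $\gamma$-almost every $(z,w)$,
$$0\leq c(z,w)-\psi(w)+\varphi(z)\lesssim f(z)g(z)^{p-1}+f(w)g(w)^{p-1}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{ends}, almost surely $\rho(z,x)\leq f(z)$, $\rho(x,y)\leq g(x)$ and $\rho(w,y)\leq f(w)$. Since $f\leq g$ and $g$ is $\frac12$-Lipschitz, the values of $g$ at the two ends of each of these pairs are within a factor $2$ of each other. All four values are thus within a factor $8$, and (i) follows.

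(ii) Apply Lemma~\ref{l5} to $\Gamma_1$ and the cost $\rho^q/q$, with $F(z)$ the conditional expectation of $\rho(z,x)$ given $z$. Since $\|F\|_q\leq W_q(\mu,m)$, the maximal inequality gives $\|g_{\Gamma_1}\|_q\lesssim\WW$. The same holds for $\Gamma_2$, so $\|f\|_q\lesssim\WW$.

The bound $k\leq24g$ follows from (i). For almost every $z$ there are $x,y,w$ with $(z,x)\in\Gamma_1$, $(x,y)\in\Gamma$, $(w,y)\in\Gamma_2$ and $\rho(z,w)\leq k(z)$. Then $\rho(z,x)\leq f(z)$ and
$$\rho(z,y)\leq k(z)+f(w)\leq\tfrac32k(z)+f(z).$$
Lemma~\ref{l5} yields $g_\Gamma\lesssim\MM(k+f)$, and $f\leq\MM f$ by continuity. Finally, by (CB) and the optimality of $\pi$, we have $\int\rho^pd\pi\lesssim W_p^p(\mu,\nu)\leq\WW^p$. Hence $\|k\|_p\lesssim\WW$ by the triangle inequality, and $\|g\|_p\lesssim\|k+f\|_p\lesssim\WW$.

(iii) The lower bound holds because $c(z,z)=0$. Given $z$, \eqref{conj} provides $x',y'$ with $(x',z)\in\Gamma$ and $(z,y')\in\Gamma$. Then $\rho(x',y')\leq3g(z)$ by \eqref{ends}, and
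$$
\varphi(z)-\psi(z)=\psi(y')-c(z,y')-\varphi(x')-c(x',z)\leq c(x',y')\lesssim g(z)^p .
$$

(iv) The lower bound is part of \eqref{conj}. Choose $y',x'$ with $(z,y')\in\Gamma$ and $(x',w)\in\Gamma$. By \eqref{conj}, \eqref{ends} and (CB),
\begin{align*}
\varphi(z)-\varphi(x)&\leq c(x,y')-c(z,y')\lesssim f(z)g(z)^{p-1},\\
\psi(y)-\psi(w)&\leq c(x',y)-c(x',w)\lesssim f(w)g(w)^{p-1},\\
c(z,w)-c(x,y)&\lesssim(f(z)+f(w))\,g(z)^{p-1}.
\end{align*}
Add the three lines, and use $\psi(y)-\varphi(x)=c(x,y)$ and $g(z)\leq8g(w)$.
\end{proof}

\section{Energy estimates}\label{S4}

This section takes place in $\R^d$. Let $K\subset\bar B_6$ be a convex body, let $\tau>0$, and let $u$ and $e\geq0$ be continuous functions on $K$. For $z,w\in K$, write
\begin{equation}\label{G}
\xi=\frac{w-z}{\tau},\qquad G(z,w)=\frac{|\xi|^p}{p}+e(w)-\frac{u(w)-u(z)}{\tau}.
\end{equation}
In the application, $u$ and $e$ are rescaled versions of $\varphi$ and $\varphi-\psi$, and $\tau$ is the ratio of the typical displacement to the size of the ball. We begin with the Hopf--Lax step.

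\begin{lemma}\label{l7}
If $G\geq0$ on $K\times K$, there is $h\in W^{1,p'}(\operatorname{int}K)$ such that, almost everywhere on $K$,
$$0\leq u-h\leq\tau e\qquad\text{and}\qquad\frac1{p'}|\nabla h|^{p'}\leq e .$$
\end{lemma}

\begin{proof}
For $t>0$ and $w\in\R^d$, let
$$Q_tu(w)=\min_{z\in K}\Big[u(z)+\frac{|w-z|^p}{p\,t^{p-1}}\Big].$$
This function is locally Lipschitz in $(t,w)$. Where it is differentiable, its derivatives are those of the bracket at a minimizing $z$, so that $\partial_tQ_tu+\frac1{p'}|\nabla Q_tu|^{p'}=0$. The assumption $G\geq0$ says that $Q_\tau u\geq u-\tau e$ on $K$. Thus $u-\tau e\leq Q_tu\leq u$ on $K$ for $0<t\leq\tau$. Integrating the equation in time, for almost every $w\in K$,
$$\frac1{p'}\int_0^\tau|\nabla Q_tu(w)|^{p'}dt\leq u(w)-Q_\tau u(w)\leq\tau e(w).$$
By Fubini's theorem and Jensen's inequality, $h=\frac1\tau\int_0^\tau Q_tu\,dt$ has the required properties.
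\end{proof}

\begin{proposition}\label{p8}
Let $v,H>0$, and let $A=(C_0p'H)^{1/p}$ with $C_0$ as in Theorem~\ref{t4}. For every $\eta>0$ there is $\delta=\delta(d,p,v,H,\eta)>0$ with the following property. Let $K,\tau,u,e$ be as above with $|K|\geq v$, and let $\omega$ be a positive measure on $K\times K$. Assume that
\begin{enumerate}
\item[(a)] for some measurable $a$ on $K$ with $|a-1|\leq\delta$, both marginals of $\omega$ are at most $a\,dx$, and both are equal to $a\,dx$ on $K\cap B_5$;
\item[(b)] $\int|\xi|^pd\omega+\int_Ke\,dx\leq H$;
\item[(c)] $|w-z|\leq\delta$ for $\omega$-almost every $(z,w)$, and $\tau^pe\leq\delta$ on $K$;
\item[(d)] $G\geq0$ on $K\times K$, and $\int G\,d\omega\leq\delta$.
\end{enumerate}
Then
$$\int_{\{|z|<1\}}(|\xi|-A)_+^p\,d\omega\leq\eta .$$
\end{proposition}

\begin{proof}
Suppose that the conclusion fails, for a fixed $\eta$, along a sequence of data indexed by $n$ with $\delta_n\to0$. We pass to subsequences freely.

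\emph{Step 1: compactness.} By Blaschke's theorem, $K_n$ converges to a convex body $K$ with $|K|\geq v$, and $1_{K_n}\to1_K$ almost everywhere. Let $h_n$ be given by Lemma~\ref{l7}. Subtracting a constant from $u_n$ and $h_n$, assume that $\int_{K_n}h_n\,dx=0$.

Each $K_n$ contains a ball whose radius is bounded below in terms of $d$ and $v$. It is therefore the image of the unit ball under a bi-Lipschitz map of $\R^d$ with uniform constants. So the Poincar\'e inequality and the Sobolev extension theorem hold on $K_n$ uniformly in $n$. Since $\int_{K_n}|\nabla h_n|^{p'}dx\leq p'H$, we may extend the $h_n$ to a bounded sequence in $W^{1,p'}(\R^d)$. It converges to some $h$, weakly in this space and strongly in $L^{p'}(B_6)$. As $p(p'-1)=p'$,
$$
\int_{K_n}|u_n-h_n|^{p'}dx\leq\int_{K_n}(\tau_n^pe_n)^{p'-1}e_n\,dx\leq\delta_n^{p'-1}H ,
$$
and consequently
\begin{equation}\label{strong}
\int_{K_n}|u_n-h|^{p'}dx\to0 .
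\end{equation}
Moreover $1_{K_n}\nabla h_n\to1_K\nabla h$ weakly in $L^{p'}$. Hence $\int_K|\nabla h|^{p'}dx\leq p'H$ and, for every non-negative $\chi\in C_c^\infty(B_5)$,
\begin{equation}\label{lsc}
\liminf_{n\to\infty}\int\chi(w)e_n(w)\,d\omega_n\geq\frac1{p'}\int_K\chi|\nabla h|^{p'}dx .
\end{equation}

Define the vector field $j_n$ by $\int F\cdot j_n\,dx=\int F(z)\cdot\xi\,d\omega_n$ for all $F\in L^{p'}(\R^d;\R^d)$. It vanishes outside $K_n$ and is bounded in $L^p$ by (a) and (b). Let $j$ be its weak limit. For $\zeta\in C_c^\infty(B_5)$, (a) gives $\int(\zeta(w)-\zeta(z))\,d\omega_n=0$, while by (c),
\begin{equation}\label{taylor}
\frac{\zeta(w)-\zeta(z)}{\tau_n}=\nabla\zeta(z)\cdot\xi+O(\delta_n|\xi|).
\end{equation}
It follows that
\begin{equation}\label{div}
\int j\cdot\nabla\zeta\,dx=0 .
\end{equation}
By density, this extends to all $\zeta\in W^{1,p'}(\R^d)$ with compact support in $B_5$.

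\emph{Step 2: the energy identity.} Fix a non-negative $\chi\in C_c^\infty(B_5)$. By (a), the function $\chi u_n$ has the same integral under both marginals of $\omega_n$. In view of \eqref{G}, this reads
$$
\int\chi(w)\Big[\frac{|\xi|^p}p+e_n(w)-G_n\Big]d\omega_n=-\int u_n(z)\,\frac{\chi(w)-\chi(z)}{\tau_n}\,d\omega_n .
$$
By \eqref{taylor}, \eqref{strong} and H\"older's inequality, the right-hand side tends to $-\int h\nabla\chi\cdot j\,dx$. This equals $\int\chi\nabla h\cdot j\,dx$, by \eqref{div} with $\zeta=\chi h$. On the left, the contribution of $G_n$ tends to zero by (d). In the term containing $|\xi|^p$, we may replace $\chi(w)$ by $\chi(z)$, by (b) and (c). With \eqref{lsc}, we obtain
\begin{equation}\label{energy}
\limsup_{n\to\infty}\int\chi(z)\frac{|\xi|^p}p\,d\omega_n\leq\int\chi\nabla h\cdot j\,dx-\frac1{p'}\int_K\chi|\nabla h|^{p'}dx .
\end{equation}

\emph{Step 3: identification of the displacement.} Let $V=|\nabla h|^{p'-2}\nabla h\in L^p(\R^d)$, so that $\nabla h=|V|^{p-2}V$ and $|V|^p=|\nabla h|^{p'}$. Consider the deficit in Young's inequality,
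$$
D(\xi,V)=\frac{|\xi|^p}p-|V|^{p-2}V\cdot\xi+\frac{|V|^p}{p'}\geq0 .
$$
We have
$$
\int\chi(z)\nabla h(z)\cdot\xi\,d\omega_n\to\int\chi\nabla h\cdot j\,dx,\qquad
\int\chi(z)|V(z)|^pd\omega_n\to\int_K\chi|V|^pdx .
$$
Thus \eqref{energy} states that $\int\chi(z)D(\xi,V(z))\,d\omega_n\to0$. The function $D$ is continuous, homogeneous of degree $p$, and vanishes only when $\xi=V$. By compactness of the unit sphere, for every $\theta>0$ there is $C_\theta$ with
$$|\xi-V|^p\leq\theta(|\xi|^p+|V|^p)+C_\theta D(\xi,V).$$
Letting $n\to\infty$ and then $\theta\to0$, we get
\begin{equation}\label{approx}
\int\chi(z)\,|\xi-V(z)|^p\,d\omega_n\to0 .
\end{equation}

Since $\chi$ is arbitrary, \eqref{approx} and (a) show that $j=V1_K$ on $B_5$. Then \eqref{div} is the hypothesis of Theorem~\ref{t4}, and so $|V|\leq A$ almost everywhere on $K\cap B_1$. Hence, $\omega_n$-almost everywhere on $\{|z|<1\}$,
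$$(|\xi|-A)_+\leq|\xi-V(z)|+|V(z)|1_{K_n\setminus K}(z).$$
Both terms tend to zero in $L^p(\omega_n)$ on this set, the first by \eqref{approx} and the second because $|K_n\setminus K|\to0$. This is a contradiction.
\end{proof}

\section{Level set estimates}\label{S5}

We return to the notation of Section~\ref{S3}, and first transfer Proposition~\ref{p8} to $M$. All the constants in this section are independent of $\mu$, $\nu$ and $\pi$. Those denoted by $C$, $A_1$, $A_2$, or implicit in $\lesssim$, are also independent of $\eta$ and $\varepsilon$.

\begin{lemma}\label{l9}
There is $A_1$ such that, for every $\eta\in(0,\frac12)$, one can find $\varepsilon\in(0,\eta)$ and $s_0>0$ with the following property. If $o\in M$, $0<s\leq s_0$, $0<\lambda\leq\varepsilon s$ and
\begin{equation}\label{hyp}
\langle g^p\rangle_{B(o,R)}\leq\lambda^p,\qquad\langle f^p\rangle_{B(o,R)}\leq(\varepsilon\lambda)^p\qquad\text{for all }R\geq s,
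\end{equation}
then $\big\langle(k-A_1\lambda)_+^p\big\rangle_{B(o,s)}\lesssim\eta\lambda^p$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be small. Take $\Psi$ and $b$ from (LF), and set $s_0=R_\varepsilon/(7\Lambda^2)$, $S=\Lambda s$ and $B^*=B(o,7\Lambda^2s)$. Define
$$
U=\{z\in\bar B(o,R_\varepsilon):|\Psi(z)|\leq6S\},\qquad K=S^{-1}\Psi(U).
$$
Then $B(o,s)\subset U\subset\bar B(o,6\Lambda^2s)$, and $S^{-1}\Psi$ maps $B(o,s)$ into $B_1$. By (LF) and (VG), $K\subset\bar B_6$ is a convex body whose volume is at least some $v>0$ independent of $\varepsilon$. We identify $U$ with $K$ through $S^{-1}\Psi$, and put
$$
\tau=\frac\lambda S,\qquad u=\frac{\tau\varphi}{\lambda^p},\qquad e=\frac{\varphi-\psi}{\lambda^p},\qquad\omega=\frac{\gamma|_{U\times U}}{bS^d}.
$$
With this notation $\xi=(\Psi(w)-\Psi(z))/\lambda$, and $m/(bS^d)$ has a density $a$ on $K$ with $|a-1|\leq\varepsilon$. We check the assumptions of Proposition~\ref{p8}.

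For $z\in U$, let $t=\min\{g(z),s\}$. Then $g\geq t/2$ on $B(z,t)\subset B^*$, so that (VG) and \eqref{hyp} give $t^{p+d}\lesssim\lambda^ps^d\leq\varepsilon^ps^{p+d}$. For $\varepsilon$ small this forces $t<s$, and therefore
\begin{equation}\label{sup}
g\lesssim\varepsilon^{p/(p+d)}s\qquad\text{on }U .
\end{equation}
Since $\tau^pe=(\varphi-\psi)/S^p$, parts (i) and (iii) of Proposition~\ref{p6} show that (c) holds for any prescribed $\delta$, once $\varepsilon$ is small enough.

By \eqref{sup} and Proposition~\ref{p6}(i), for $\varepsilon$ small, $\gamma$-almost every pair with one point in $U$ has length less than $s$. If this point lies in $K\cap B_5$, the other one lies in $B^*$ and its image under $\Psi$ has norm less than $6S$, so it belongs to $U$. As both marginals of $\gamma$ are $m$, this proves (a).

By parts (i) and (iii) of Proposition~\ref{p6}, the left-hand side of (b) is at most $C\lambda^{-p}\langle g^p\rangle_{B^*}$. It is thus bounded by a constant $H$ independent of $\varepsilon$.

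Finally,
$$
\lambda^pG(z,w)=\Big[\frac{|\Psi(w)-\Psi(z)|^p}p-c(z,w)\Big]+\big[c(z,w)-\psi(w)+\varphi(z)\big].
$$
Both brackets are non-negative on $U\times U$. By (LF), Proposition~\ref{p6}(iv), H\"older's inequality and \eqref{hyp},
$$
\int G\,d\omega\lesssim\varepsilon H+\lambda^{-p}\langle fg^{p-1}\rangle_{B^*}\lesssim\varepsilon ,
$$
which gives (d).

Proposition~\ref{p8} therefore applies when $\varepsilon$ is small in terms of $\eta$. Since $\rho(z,w)\leq\Lambda\lambda|\xi|$, the conditional Jensen inequality yields the claim with $A_1=\Lambda A$.
\end{proof}

Lemma~\ref{l9} says nothing about balls of radius less than $\lambda/\varepsilon$. We exclude them by truncating the maximal function. Given $\eta$ and the corresponding $\varepsilon$, define
$$
N(z)=\sup_{B(o,R)\ni z}\,\min\Big\{\varepsilon R,\ \langle g^p\rangle_{B(o,R)}^{1/p}\Big\}.
$$
This function is bounded and lower semicontinuous, and $N^p\leq\MM(g^p)$. The truncation only costs a constant factor. Indeed $g\geq g(z)/2$ on $B(z,g(z))$ and $\varepsilon<\frac12$, whence
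\begin{equation}\label{gN}
\varepsilon g\leq N .
\end{equation}

\begin{proposition}\label{p10}
There is $A_2\geq1$ with the following property. For every $\eta\in(0,\frac12)$ there is $C_\eta$ such that, for all $\lambda>C_\eta\|g\|_p$,
$$
m(N>A_2\lambda)\lesssim\eta\,m(N>\lambda)+m\big(\MM(f^p)>(\varepsilon\lambda)^p\big).
$$
\end{proposition}

\begin{proof}
Call $B(o,R)$ \emph{heavy} if $\varepsilon R>\lambda$ and $\langle g^p\rangle_{B(o,R)}>\lambda^p$. The set $\{N>\lambda\}$ is the union of the heavy balls. A heavy ball has measure less than $C_\eta^{-p}$. By (VG), we can choose $C_\eta$ so that its radius is at most $s_0/90$.

For each centre $o$ of a heavy ball, choose a heavy ball $B(o,R_o)$ such that no ball $B(o,R)$ with $R\geq2R_o$ is heavy. The balls $B(o,2R_o)$ cover $\{N>\lambda\}$. By the Vitali covering lemma, there is an at most countable disjoint family $B(o_i,R_i)$, with $R_i=R_{o_i}$, such that the balls $B^i=B(o_i,10R_i)$ cover $\{N>\lambda\}$. In particular,
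\begin{equation}\label{cover}
\sum_im(B^i)\lesssim m(N>\lambda).
\end{equation}
The indices for which $B(o_i,R_i)\subset\{\MM(f^p)>(\varepsilon\lambda)^p\}$ contribute at most a constant times the measure of this set to the sum in \eqref{cover}. It is thus enough to show that, for every other index, $B=B^i$ satisfies
\begin{equation}\label{goal}
m\big(B\cap\{\MM(g^p)>(A_2\lambda)^p\}\big)\lesssim\eta\,m(B).
\end{equation}

For such an index, both inequalities in \eqref{hyp} hold at $o_i$ for all $R\geq2R_i$. Apply Lemma~\ref{l9} with $s=90R_i$. As $\varepsilon^p\leq\eta$, the function
$$F=\big((k-A_1\lambda)_++f\big)1_{9B}$$
satisfies $\|F\|_p^p\lesssim\eta\lambda^pm(B)$. By Proposition~\ref{p6}(ii), the averages of $k+f$ over the balls $B(o_i,R)$, $R\geq2R_i$, are at most $C\lambda$. The same proposition and \eqref{loc}, used on $3B$, then give
$$g\lesssim\MM(k+f)\lesssim\lambda+\MM F\qquad\text{on }3B .$$
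A second use of \eqref{loc}, now on $B$, yields
$$\MM(g^p)\leq C\lambda^p+C\,\MM\big((\MM F)^p\big)\qquad\text{on }B ,$$
with $C\geq1$. If $A_2^p=2C$, the set in \eqref{goal} is contained in $\{\MM((\MM F)^p)>\lambda^p\}$. By the weak $(1,1)$ and the $L^p$ maximal inequalities, its measure is $\lesssim\lambda^{-p}\|F\|_p^p\lesssim\eta\,m(B)$.
\end{proof}

\section{Proofs of Theorems~\ref{t2} and~\ref{t3}}\label{S6}

Both theorems follow from the next statement.

\begin{proposition}\label{p11}
Let $c$ be one of the costs of Section~\ref{S2}, and let $p\leq q<\infty$. If $\pi$ minimizes $\int c\,d\pi$ among the couplings of $\mu$ and $\nu$, then $\int\rho^qd\pi\lesssim\WW^q$.
\end{proposition}

\begin{proof}
For $q=p$ this follows from (CB) and the triangle inequality for $W_p$. Let $q>p$, and write
$$\|N\|_q^q=A_2^q\int_0^\infty q\lambda^{q-1}m(N>A_2\lambda)\,d\lambda .$$
Bound the measure by $1$ for $\lambda\leq C_\eta\|g\|_p$, and by Proposition~\ref{p10} otherwise. This gives
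$$
\|N\|_q^q\leq A_2^q\Big(C_\eta^q\|g\|_p^q+C\eta\|N\|_q^q+C\varepsilon^{-q}\int_M\MM(f^p)^{q/p}dm\Big).
$$
Since $A_2$ and $C$ do not depend on $\eta$, we may fix $\eta$ with $CA_2^q\eta\leq\frac12$. This also fixes $\varepsilon$ and $C_\eta$. As $N$ is bounded, the middle term can be absorbed. By \eqref{gN}, the maximal inequality in $L^{q/p}(m)$ and Proposition~\ref{p6}(ii),
\begin{equation}\label{gq}
\|g\|_q\leq\varepsilon^{-1}\|N\|_q\lesssim\|g\|_p+\|f\|_q\lesssim\WW .
\end{equation}
By Proposition~\ref{p6}(i), $\int\rho^qd\pi\leq2^q\|g\|_q^q$, and the claim follows.
\end{proof}

Theorem~\ref{t2} is the case $c=\rho^p/p$.

For Theorem~\ref{t3}, let $c$ be given by \eqref{breg}. Since $M$ is convex and $\nabla^2\Phi$ is bounded and uniformly positive, $T$ is bi-Lipschitz from $M$ onto $T(M)$. The difference $\frac12|x-T(y)|^2-c(x,y)$ is the sum of a function of $x$ and a function of $y$. Hence the image of $\pi$ under $(x,y)\mapsto(x,T^{-1}(y))$ is optimal for $c$ between $\mu$ and $(T^{-1})_\#\nu$. We have $W_q((T^{-1})_\#\nu,m)\lesssim W_q(\nu,m')$ and $|y-T(x)|\lesssim|T^{-1}(y)-x|$, so Proposition~\ref{p11} gives Theorem~\ref{t3}.

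\begin{remark}\label{r1}
Neither endpoint can be added to Theorem~\ref{t2}.

For $p=1$, let $m$ be uniform on $[0,1]^2$, let $\mu$ be uniform on $\{0,\frac1L,\ldots,\frac{L-1}L\}^2$, and let $\nu$ be the translate of $\mu$ by $(\frac1L,0)$. Consider the coupling which fixes the common atoms and sends each $(0,y)$ to $(1,y)$. It is $1$-optimal, as one sees by testing with the first coordinate. For this coupling $(\int\rho^qd\pi)^{1/q}=L^{-1/q}$, whereas $\WW\lesssim L^{-1}$.

For $q=\infty$, take $p=2$ and $\mu=m$ uniform on the flat torus. Let $\nu=(\mathrm{id}+tF)_\#m$ for a smooth vector field $F$. The optimal displacement divided by $t$ is a gradient, is bounded in $L^2$, and its divergence tends to $\operatorname{div}F$ in the sense of distributions as $t\to0$. It therefore converges weakly to $\nabla\Delta^{-1}\operatorname{div}F$. So Theorem~\ref{t2} contains the classical inequality $\|\nabla\Delta^{-1}\operatorname{div}F\|_q\lesssim\|F\|_q$ for $2\leq q<\infty$, which is false for $q=\infty$.
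\end{remark}

\section{Proof of Theorem~\ref{t1}}\label{S7}

It remains to bound $\WW$ for empirical measures. The next lemma is classical for uniform measures. For completeness we include the heat kernel proof, following \cite{AST19,L17,Z19}.

\begin{lemma}\label{l13}
For every $1\leq q<\infty$, $\E[W_q^q(\mu^n,m)]\lesssim r_n^q$.
\end{lemma}

\begin{proof}
We may assume that $q>2$. We only use that the density of $m$ is bounded above and below by positive constants. This property is preserved by bi-Lipschitz maps, so a convex body may be replaced by $[0,1]^d$. The cube is the image of the torus $(\R/2\mathbb Z)^d$ under the $1$-Lipschitz folding map, through which $m$ can be lifted by reflection. It thus suffices to consider manifolds.

Let $P_t$ be the heat semigroup of $M$, with kernel $\mathsf p_t$. We use the standard bounds (see e.g.~\cite{AG19})
$$
\mathsf p_s(x,y)+\sqrt s\,|\nabla_x\mathsf p_s(x,y)|\lesssim s^{-d/2}e^{-\rho(x,y)^2/(Cs)}\quad(s\leq1),\qquad
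|\nabla_x\mathsf p_s|\lesssim e^{-s/C}\quad(s\geq1).
$$
Take $t=n^{-2/d}$. The first bound gives $W_q(P_t\alpha,\alpha)\lesssim\sqrt t\lesssim r_n$ for every probability measure $\alpha$. We are left with $W_q(P_t\mu^n,P_tm)$.

Let $u_1$ and $u_0$ be the densities of $P_t\mu^n$ and $P_tm$, and let $F$ solve $-\Delta F=u_1-u_0$. The densities $u_s=(1-s)u_0+su_1$ solve the continuity equation with velocity $\nabla F/u_s$, and $u_s\gtrsim1-s$. Therefore
$$
W_q(P_t\mu^n,P_tm)\leq\int_0^1\Big(\int_M|\nabla F|^qu_s^{1-q}\,d\mathrm{vol}\Big)^{1/q}ds\lesssim\|\nabla F\|_q .
$$
Now $\nabla F(x)=\frac1n\sum_i\big(J(x,X_i)-\E J(x,X_i)\big)$, where
$$J(x,y)=\int_t^\infty\nabla_x\mathsf p_s(x,y)\,ds,\qquad|J(x,y)|\lesssim\big(\rho(x,y)+\sqrt t\,\big)^{1-d}.$$
By Rosenthal's inequality and (VG), uniformly in $x$,
$$
\E|\nabla F(x)|^q\lesssim\Big(\frac1n\int_M|J(x,\cdot)|^2dm\Big)^{q/2}+n^{1-q}\int_M|J(x,\cdot)|^qdm\lesssim r_n^q+n^{-q/d}.
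$$
Integration in $x$ completes the proof.
\end{proof}

For $q\geq p$, Theorem~\ref{t2} applied to $\pi=\frac1n\sum_i\delta_{(X_i,Y_{\sigma(i)})}$ gives
$$
\frac1n\sum_{i=1}^n\rho(X_i,Y_{\sigma(i)})^q\lesssim W_q^q(\mu^n,m)+W_q^q(\nu^n,m).
$$
We take expectations and use Lemma~\ref{l13}. The case $q<p$ follows from H\"older's inequality. This proves Theorem~\ref{t1}.

\begin{remark}
As in \cite{GKT26}, higher moments imply concentration of the cost. The function $W_p^p(\mu^n,\nu^n)$ is Lipschitz on $M^{2n}$, and the square of its gradient is almost everywhere at most $2p^2n^{-2}\sum_i\rho(X_i,Y_{\sigma(i)})^{2p-2}$. The Poincar\'e inequality for $m^{\otimes2n}$ has a constant independent of $n$. Hence, by Theorem~\ref{t1}, for every $p>1$,
$$
\operatorname{Var}\big(r_n^{-p}\,W_p^p(\mu^n,\nu^n)\big)\lesssim\frac1{nr_n^2}.
$$
The right-hand side is $n^{2/d-1}$ for $d\geq3$, and $1/\log n$ for $d=2$.
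\end{remark}

\end{document}
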